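\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
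\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sS}{\mathsf S}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sN}{\mathsf N}
\newcommand{\sh}{\mathsf h}
\newcommand{\Qm}{Q_{\rm m}}
\newcommand{\Qb}{Q_{\rm b}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
\begin{Large}
An atomistic derivation of von-Kármán plate theory\\[1mm] at positive temperature
\end{Large}
\\[0.5cm]
Claude. Autonomous unpublished manuscript
\\[1cm]
\end{center}

\begin{abstract}
We derive the \emph{Nelson--Peliti theory} of thermally fluctuating von-Kármán plates from the Gibbs measure of a nonlinear, frame indifferent particle system. We consider a periodic film of width $1/\eps$ at temperature $\theta\eps^2$ whose bending and stretching decouple at the harmonic level. The law of its displacement and its free energy agree, up to a power of $\eps$, with those of a non-Gaussian continuum measure, after correcting for a \emph{thermal contraction} which diverges logarithmically. Monolayers and ultrathin films are included. The number of layers and the coupling constant $\theta$ may grow like a small power of $1/\eps$, so that the result reaches into the strongly coupled regime.
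\end{abstract}

\section{Introduction}

This paper identifies the continuum theory which describes an atomistic plate in thermal equilibrium. We start from the Gibbs measure of a nonlinear, frame indifferent particle system and arrive at the Gibbs measure of the von-Kármán functional.

At zero temperature the corresponding passage is well understood. Friesecke, James and Müller \cite{FJM} obtained the von-Kármán functional as a $\Gamma$-limit of three-dimensional elasticity. Starting from atoms, Schmidt \cite{Sch} derived Kirchhoff's theory, and Braun and Schmidt \cite{BS} derived von-Kármán theory, including a version for finitely many layers. The equations of motion were treated in \cite{BuS}. These results concern configurations of extremely small energy. If the film is $1/\eps$ atomic distances wide and has aspect ratio $h$, the von-Kármán scale is a total energy of $h^5/\eps^3$ in atomic units, which is of order $\eps^2$ for an ultrathin film. In a real sheet a single degree of freedom carries far more thermal energy than this. Physicists therefore describe graphene and other two-dimensional crystals by the formal probability measure $\exp(-E_{\rm vK}/\theta)$. This model goes back to Nelson and Peliti \cite{NP}, who observed that thermal ripples stiffen a sheet, and it underlies the theory of anomalous elasticity \cite{AL,LR}.

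To our knowledge, this measure has not been derived from a particle model before. For bulk crystals at positive temperature, Kotecký and Luckhaus \cite{KL} obtained nonlinear elasticity as a large deviation principle, and Adams, Buchholz, Kotecký and Müller \cite{ABKM} proved a Gaussian scaling limit at fixed low temperature. For scalar interfaces with Laplacian interaction the known scaling limits are Gaussian as well \cite{CDH,Tho}. In a plate, by contrast, the geometric nonlinearity survives in the limit.

Our first result, Theorem~\ref{thm:main}, provides the derivation. At temperature $T=\theta\eps^2$ the displacement is distributed according to a non-Gaussian thermal von-Kármán measure, and the free energies agree as well. No convexity is assumed, and the Gibbs measure is not restricted to nearly flat configurations. The error is a power of $\eps$, uniformly for $\theta$ up to a small power of $1/\eps$. Thus the continuum model remains valid for films much larger than the thermal length $T^{-1/2}$, where it is strongly coupled.

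Second, the derivation produces a term which is absent at zero temperature. The film contracts when heated, by an amount proportional to $T\log(1/\eps)$. This effect was predicted within the quasi-harmonic approximation, see \cite{Lif,AGK}. Corollary~\ref{cor:regimes} proves it for the anharmonic model. The corollary also recovers the minimizers of the zero temperature theory when $\theta\log(1/\eps)\to0$, and shows how they change when this product has a positive limit.

We assume periodic boundary conditions and the absence of a linear coupling between bending and stretching. The latter holds for all mirror symmetric films. We do not determine the behavior of the continuum measure as $\theta\to\infty$. In particular, the existence of the flat phase conjectured in \cite{NP} is not addressed.

The main technical difficulty is that a typical configuration has energy of order one, which is $\eps^{-2}$ times the von-Kármán scale. Rigidity estimates applied to it give no useful information. Instead, we use Talagrand's transport inequality \cite{Tal} to write the configuration as a harmonic field plus a shift, and apply rigidity to the shift alone. This is in the spirit of the variational method of Barashkov and Gubinelli \cite{BG}. We then construct a volume preserving change of variables which rotates the thermal vibrations along with the macroscopic plate. In the new variables the Gibbs measure is almost a product, so that the anharmonic vibrations never have to be integrated out. The continuum measure is constructed by the classical argument of E.~Nelson \cite{Nel}.

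Section~\ref{sec:results} describes the model and states the results. Section~\ref{sec:prep} collects rigidity estimates and Gaussian estimates and constructs the limit measure. The convergence results are proved in Section~\ref{sec:proofs}.

\section{Models and Results}\label{sec:results}

\subsection{Atomic Model}

We use atomic units, set Boltzmann's constant to one, and write $p=(p',p_3)$ for $p\in\R^3$. Fix a lattice $\cL=\Z a_1+\Z a_2\subset\R^2=\R^2\times\{0\}$ of unit covolume. The reference film $\mathcal X\subset\R^3$ is a disjoint union of translates $p_j+\cL$, $j=1,\dots,m$. We choose the origin such that $p_1'=0$ and $\sum_j(p_j)_3=0$.

Atoms interact within the translates of a finite cell $\cC=\{z^1,\dots,z^r\}\subset\mathcal X$. The discrete gradient of $y\colon\mathcal X\to\R^3$ at $x\in\cL$ is
\[ \bar\nabla y(x)=\Big(y(x+z^i)-\frac1r\sum_{l=1}^r y(x+z^l)\Big)_{i=1,\dots,r}. \]
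It belongs to the space $\mathcal M$ of $3\times r$ matrices whose columns sum to zero. Let $Z=\bar\nabla\id$. We make the following assumptions on the cell and on the cell energy $W\colon\mathcal M\to[0,\infty]$.
\begin{itemize}
\item[{\bf (C)}] The cell contains $p_1,\dots,p_m$. For $i=1,2$, the set $\cC\cap(\cC+a_i)$ contains the vertices of a nondegenerate triangle.
\item[{\bf (G)}] $W$ is a Borel function which is $C^4$ on a closed ball of radius $r_0>0$ about $Z$. We have $W(Z)=0$, and for some $c_0>0$, all $Y\in\mathcal M$ and all $R\in\SO(3)$,
\[ W(RY)=W(Y)\ge c_0\dist^2(Y,\SO(3)Z). \]
\end{itemize}
We set $Q=D^2W(Z)$ and $Q_3=D^3W(Z)$, and we use the same letter for a quadratic form, its bilinear form and its Hermitian extension.

For symmetric $G,K\in\R^{2\times2}$ and shifts $s=(s_1,\dots,s_m)\in(\R^3)^m$ with $s_1=0$, let $\sS(G,K,s)\in\mathcal M$ be the discrete gradient at $x=0$ of the displacement
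\begin{equation}\label{eq:Sdef}
 p\mapsto\big(Gp'+p_3Kp',\,-\tfrac12Kp'\cdot p'\big)+s_j,\qquad p\in p_j+\cL.
\end{equation}
By Lemma~\ref{lem:rigid} below, $Q\circ\sS$ is positive definite. For given $G,K$ it therefore has a unique minimizer $s^*(G,K)$, which is linear in $(G,K)$. We write $\sS^*(G,K)=\sS(G,K,s^*(G,K))$ and define the membrane and bending forms
\[ \Qm(G)=Q(\sS^*(G,0)),\qquad \Qb(K)=Q(\sS^*(0,K)). \]
Our last assumption is that they decouple.
\begin{itemize}
\item[{\bf (S)}] $Q(\sS^*(G,K))=\Qm(G)+\Qb(K)$ for all $G,K$.
\end{itemize}
This holds whenever the reflection at the midplane is a symmetry of the film and its energy, because this reflection maps $(G,K)$ to $(G,-K)$.

The film is allowed to depend on $\eps$. To quantify this, let $\mathfrak m\ge2$ be an upper bound for $r$, $\max_i|z^i|$, the inverse areas of the triangles in {\bf (C)}, $1/c_0$, $1/r_0$, and the $C^4$ norm of $W$ on the ball in {\bf (G)}.

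\begin{example}\label{ex:films}
In the model of \cite{BS} with $\nu\ge2$ layers, let $\cC$ be a column of $\nu-1$ unit cubes and let $W$ be the sum of their cell and surface energies, assumed to be $C^4$ near the well. Comparing adjacent cubes shows that {\bf (G)} holds, with $\mathfrak m$ polynomial in $\nu$. The antiplane symmetry considered in \cite{BS}, which mass-spring models have, implies {\bf (S)}. The matrix $\sS(G,K,s)$ collects the limiting discrete strains found there, and \eqref{eq:EvK} below is the corresponding finite layer functional in different units. As $W=\infty$ is allowed, Lennard-Jones-type bonds restricted to a neighborhood of the well are included.

Monolayers are admissible too. For graphene one can take for $\cC$ a patch of hexagons and for $W$ a sum of harmonic terms in its bond lengths, bond angles and dihedral angles, again restricted to a neighborhood of the well.
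\end{example}

Now let $L\in\N$, $\eps=1/L$, $\Lambda=\cL/L\cL$ and $\T=\R^2/\cL$. Let $\cD$ be the space of $L\cL$-periodic maps $w\colon\mathcal X\to\R^3$ with $\sum_{x\in\Lambda}w(x+p_1)=0$. We impose a macroscopic strain $\eps^2A$, with $A\in\R^{2\times2}$ symmetric, by considering the deformations
\[ y(p)=p+\eps^2(Ap',0)+w(p),\qquad w\in\cD. \]
The deflection of $w$ is $v_w(x)=w_3(x+p_1)$. Given a load $f\in W^{1,\infty}(\T)$, the energy is
\[ E(w)=\sum_{x\in\Lambda}W(\bar\nabla y(x))+E_{\rm nonpen}(y)+\eps^4\sum_{x\in\Lambda}f(\eps x)\,v_w(x). \]
Here $E_{\rm nonpen}$ is any Borel function with values in $[0,\infty]$ which vanishes if $\max_x|\bar\nabla y(x)-Z|\le r_0$. It may be zero, or it may model self-avoidance. The Gibbs measure at temperature $T=\theta\eps^2$ is
\[ \mu_\eps(dw)=\frac{e^{-E(w)/T}\,dw}{\cZ_\eps(A,f)},\qquad \cZ_\eps(A,f)=\int_{\cD}e^{-E(w)/T}\,dw. \]
We measure the size of the data by
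\[ \Theta=\mathfrak m+\theta+\theta^{-1}+|A|+\|f\|_{W^{1,\infty}}. \]

\subsection{The Thermal von-Kármán Measure}

For $U\colon\T\to\R^2$ and $V\colon\T\to\R$ of mean zero, set $e(U)=\sym\nabla U$, $g(V)=\frac12\nabla V\otimes\nabla V$ and
\begin{equation}\label{eq:EvK}
 E_{\rm vK}(U,V;A)=\int_\T\tfrac12\Qm\big(A+e(U)+g(V)\big)+\tfrac12\Qb(\nabla^2V)+fV.
\end{equation}
For a field $G$ of symmetric matrices, let $\cU G$ be the mean zero minimizer of $U\mapsto\int\Qm(G+e(U))$ and let $\Pi G=G+e(\cU G)$. These are Fourier multipliers of order $-1$ and $0$, and $\Pi$ is an orthogonal projection for $\int\Qm$. We define
\[ \cY(V)=\frac12\int_\T\Qm\Big(\Pi g(V)-\int_\T g(V)\Big). \]
The minimum over $U$ of the membrane term in \eqref{eq:EvK} is then $\frac12\Qm(A+\int g(V))+\cY(V)$.

Fourier series on $\T$ are indexed by $\cL^*=\{k:k\cdot\cL\subset2\pi\Z\}$, and a subscript $N$ denotes the part with $|k|\le N$. Let $\gamma_{\rm vK}$ be the law of the centered stationary Gaussian field $V$ with
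\[ \hat V(0)=0,\qquad \E|\hat V(k)|^2=\theta/\Qb(k\otimes k)\quad(k\ne0). \]
It is continuous, but $\nabla V$ is only a distribution. We write $X^\circ=X-\E X$ for centering with respect to the Gaussian measure at hand and set
\begin{equation}\label{eq:VN}
 \cV_N=\frac1\theta\Big[\frac12\Qm\Big(A+\int_\T g(V_N)^\circ\Big)+\cY(V_N)^\circ+\int_\T fV_N\Big].
\end{equation}
Up to an additive constant, the centering only replaces $A$ by $A-\E g(V_N)$.

\begin{proposition}\label{prop:construct}
As $N\to\infty$, $\cV_N$ converges in $L^2(\gamma_{\rm vK})$ to a limit $\cV$, and $g(V_N)^\circ$ converges in $L^2(\gamma_{\rm vK};H^{-2})$ to a limit $g(V)^\circ$. Moreover, $e^{-\cV}\in L^q(\gamma_{\rm vK})$ for all $q<\infty$.
\end{proposition}

We set $\cZ_{\rm vK}(A,f)=\int e^{-\cV}d\gamma_{\rm vK}$. Let $V$ have the law $e^{-\cV}\gamma_{\rm vK}/\cZ_{\rm vK}(A,f)$, and let $\tilde U$ be an independent Gaussian field of mean zero with formal density $\exp(-\frac1{2\theta}\int\Qm(e(\tilde U)))$. The \emph{thermal von-Kármán measure} $\mu_{\rm vK}^{\theta,A}$ is the law of
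\[ (U,V)=\big(\tilde U+\cU g(V)^\circ,\,V\big)\in H^{-2}(\T;\R^2)\times C(\T). \]
This is the renormalized version of $\exp(-E_{\rm vK}/\theta)\,dU\,dV$.

\subsection{The Convergence Result}

The \emph{harmonic measure} $\gamma$ is the standard Gaussian measure on $\cD$ for the norm
\[ \|w\|^2=\frac1T\sum_{x\in\Lambda}Q(\bar\nabla w(x)). \]
We define the \emph{thermal strain} $A_\eps$ as the symmetric matrix with
\begin{equation}\label{eq:Aeps}
 \Qm(A_\eps,G)=\frac1{2T}\int Q_3\big[\bar\nabla w(0),\bar\nabla w(0),\sS^*(G,0)\big]\,\gamma(dw)\quad\text{for all }G.
\end{equation}
It does not depend on $T$, $A$ or $f$. Finally, the rescaled in-plane displacement is the measure
\[ u_\eps=\frac{\eps^2}m\sum_{j=1}^m\sum_{x\in\Lambda}\frac{w'(x+p_j)}\eps\,\delta_{\eps(x+p_j')}\in H^{-2}(\T;\R^2). \]

\begin{theorem}\label{thm:main}
There is a $\delta>0$, depending only on $\cL$, with the following property. Assume {\bf (C)}, {\bf (G)}, {\bf (S)} and $\Theta\le\eps^{-\delta}$, and let $A^*=A+\theta A_\eps$.

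\smallskip\noindent{\rm a)} There is a coupling of $w\sim\mu_\eps$ and $(U,V)\sim\mu_{\rm vK}^{\theta,A^*}$ such that, with probability at least $1-\eps^\delta$,
\[ \max_{p\in\mathcal X}|w_3(p)-V(\eps p')|+\|u_\eps-U\|_{H^{-2}}\le\eps^\delta. \]

\noindent{\rm b)} With a number $C_\eps$ which depends neither on $A$ nor on $f$,
\[ \big|\log\cZ_\eps(A,f)-\log\cZ_{\rm vK}(A^*,f)-C_\eps\big|\le\eps^\delta. \]

\noindent{\rm c)} We have $|A_\eps-\mathsf M\log(1/\eps)|\le\mathfrak m^{1/\delta}$, where $\mathsf M$ is the positive definite matrix
\[ \mathsf M=\frac1{8\pi^2}\int_{S^1}\frac{n\otimes n}{\Qb(n\otimes n)}\,dn. \]
\end{theorem}

\begin{corollary}\label{cor:regimes}
Fix the film and the load, and let $\eps\to0$. Let $v_\eps\in C(\T)$ be the piecewise affine interpolation of $\eps x\mapsto v_w(x)$.

\smallskip\noindent{\rm a)} If $\theta$ and $A_0$ are fixed and $A=A_0-\theta A_\eps$, then $(u_\eps,v_\eps)$ converges in law to $\mu_{\rm vK}^{\theta,A_0}$. This measure is not Gaussian.

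\smallskip\noindent{\rm b)} Let $\theta$ be fixed. If $A$ minimizes the free energy $-\log\cZ_\eps(\cdot,f)$ on $\{|A|\le\frac12\eps^{-\delta}\}$ up to a bounded error, then the macroscopic strain is
\[ \eps^2A=-T\big(\mathsf M\log(1/\eps)+O(1)\big). \]

\noindent{\rm c)} Let $A$ be fixed, $\theta\ge2\eps^\delta$ and $\theta\log(1/\eps)\to t\in[0,\infty)$. Then the distance in $C(\T)$ from $v_\eps$ to the set of minimizers of $V\mapsto\min_UE_{\rm vK}(U,V;A+t\mathsf M)$ tends to zero in probability.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item If the bending rigidity is isotropic, $\Qb(n\otimes n)=\kappa$, then $\mathsf M=\Id/(8\pi\kappa)$. The linear thermal expansion coefficient is then $-\log(1/\eps)/(8\pi\kappa)+O(1)$. The anharmonicity of the bonds only enters the bounded term.
\item In Example~\ref{ex:films} the aspect ratio is $h=(\nu-1)\eps$. A temperature $T=\theta_0h^5/\eps^3$ on the von-Kármán scale corresponds to $\theta=\theta_0(\nu-1)^5$. Hence the theorem also covers thin films with $\nu\to\infty$, as long as $\nu$ is bounded by a small power of $1/\eps$.
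\item If $\Theta$ is a much smaller power of $1/\eps$ than $\eps^{-\delta}$, the errors are bounded by a large power of $1/\Theta$. Power laws for the size of the deflection in the continuum model as $\theta\to\infty$ would therefore carry over to every film considered here.
\end{enumerate}
\end{remark}

\section{Preparations}\label{sec:prep}

We call a sequence of films and data \emph{admissible} if $L\to\infty$ and $\Theta=L^{o(1)}$. It suffices to prove a) and b) of Theorem~\ref{thm:main} along every admissible sequence, for large $L$, with an error $L^{-\beta}$ where $\beta>0$ may depend on the sequence. Indeed, counterexamples for $\delta=1/j$, $j\in\N$, would form an admissible sequence without such a $\beta$. (The number $C_\eps$ will be given by a formula which does not involve $A$ or $f$.) Asymptotic statements in the proof of the theorem refer to a fixed admissible sequence.

The letters $c,C$ denote positive constants between $\mathfrak m^{-C_0}$ and $\mathfrak m^{C_0}$, where $C_0$ depends only on $\cL$. Thus they are of size $L^{o(1)}$. The same convention applies to $O(\cdot)$, except that an exponent $O(1)$ depends at most on $\cL$.

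For $\phi$ defined on $\Lambda$ we write $\av\phi=L^{-2}\sum_x\phi(x)$, $\partial_i\phi(x)=\phi(x+a_i)-\phi(x)$ and $\hat\phi(k)=\av{\phi\,e^{-i\eps k\cdot x}}$. Here $k\in\cL^*/L\cL^*$, and $|k|$ is the length of a shortest representative. Functions on $\T$ are regarded as functions on $\Lambda$ by evaluating them at $\eps x$. For trigonometric polynomials of degree at most $cL$, the average $\av\cdot$ equals the integral, and by Bernstein's inequality the maxima over $\Lambda$ and over $\T$ are comparable.

\subsection{Rigidity and Long Waves}

Throughout, $\Omega$ denotes a skew symmetric $3\times3$ matrix. Let $Y^\perp$ be the component of $Y\in\mathcal M$ orthogonal to all $\Omega Z$, and let $Dw=(\bar\nabla w)^\perp$. By {\bf (G)}, $Q(Y)=Q(Y^\perp)\ge c|Y^\perp|^2$. Differentiating the identity $DW(Y)[\Omega Y]=0$ twice at $Z$ gives
\begin{equation}\label{eq:ward}
 Q_3[\Omega Z,Y,Y']=-Q(\Omega Y,Y')-Q(Y,\Omega Y').
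\end{equation}
For $a\in\R^2$ let $B(a)$ be the skew symmetric matrix with $B(a)p=(-p_3a,\,a\cdot p')$. Then
\begin{equation}\label{eq:Bsquare}
 -\tfrac12B(a)^2Z=\sS(\tfrac12a\otimes a,0,s^a),\qquad s^a_j=\tfrac12|a|^2(p_j-p_1)_3\,e_3.
\end{equation}

\begin{lemma}\label{lem:rigid}
{\rm a)} Let $d(x)=\dist(\bar\nabla y(x),\SO(3)Z)=|\bar\nabla y(x)-R(x)Z|$ with $R(x)\in\SO(3)$. Then $|\partial_iR(x)|+|\partial_i\bar\nabla y(x)|\le C(d(x)+d(x+a_i))$.

\smallskip\noindent{\rm b)} For every $w\colon\mathcal X\to\R^3$,
\begin{align*}
 |\partial_i\bar\nabla w(x)|&\le C\big(|Dw(x)|+|Dw(x+a_i)|\big),\\
 |w(x+a_i+p_j)-w(x+p_j)|&\le C\big(|\bar\nabla w(x)|+|\bar\nabla w(x+a_i)|\big).
\end{align*}

\noindent{\rm c)} $|G|+|K|+|s|\le C|\sS(G,K,s)^\perp|$.
\end{lemma}

\begin{proof}
The cells $x+\cC$ and $x+a_i+\cC$ share a triangle. Two rotations, or two skew symmetric matrices, which differ by at most $t$ on two of its edges differ by at most $Ct$. This gives a) and the first estimate in b). The second one follows by passing through a common atom.

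For c) let $t=|\sS(G,K,s)^\perp|$. The discrete gradient of \eqref{eq:Sdef} at $x$ is $\sS(G,K,s)-B(Kx)Z$, so b) gives $|K|\le Ct$. Hence $|\sS(G,0,s)-\Omega Z|\le Ct$ for some $\Omega$. By {\bf (C)}, the cell contains a pair $z,z+a_i$, and comparing these two columns gives $|(Ga_i,0)-\Omega a_i|\le Ct$ for $i=1,2$. As $G$ is symmetric and $\Omega$ is skew, $|G|+|\Omega|\le Ct$. Comparing the columns of $p_1$ and $p_j$ now bounds $s_j$.
\end{proof}

The optimality of $s^*$ and {\bf (S)} give, for every $s$,
\begin{equation}\label{eq:orth}
 Q\big(\sS(G',K',s),\sS^*(G,K)\big)=\Qm(G',G)+\Qb(K',K).
\end{equation}
Together with \eqref{eq:ward} and \eqref{eq:Bsquare} this implies
\begin{equation}\label{eq:cubic}
 \tfrac12Q_3\big[B(a)Z,B(a)Z,\sS^*(G,K)+\Omega Z\big]=\Qm(\tfrac12a\otimes a,G).
\end{equation}

Let $c_1$ be a small constant. The part of $w\in\cD$ with frequencies $|k|\le c_1L$ can be written uniquely as
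\[ \cI(u,v,s)(p)=\big(\eps u-\eps p_3\nabla v,\;v\big)(\eps p')+\eps^2s_j(\eps p'),\qquad p\in p_j+\cL, \]
with trigonometric polynomials $u,v,s$, where $s_1=0$ and $u,v$ have mean zero. We call $(u,v,s)$ the \emph{long wave coordinates} of $w$. Note that $v$ is the low frequency part of $v_w$. Let $\Omega_u$ be the skew symmetric part of $\nabla u$, extended by zeros, and let
\[ n_k=|k||\hat u(k)|+|k|^2|\hat v(k)|+|\hat s(k)|. \]
Taylor expansion of $e^{i\eps k\cdot z'}$ for $z\in\cC$ shows that, at frequencies $|k|\le c_1L$,
\begin{equation}\label{eq:longwave}
 \widehat{\bar\nabla w}=\eps B(\widehat{\nabla v})Z+\eps^2\hat\Omega_uZ+\eps^2\sS\big(\widehat{e(u)},-\widehat{\nabla^2v},\hat s\big)+O(\eps^3|k|n_k).
\end{equation}
By Lemma~\ref{lem:rigid}c), we can choose $c_1$ so small that at these frequencies
\begin{equation}\label{eq:symbol}
 \eps^{-4}Q(\widehat{\bar\nabla w})=\big(1+O(\eps|k|)\big)\,Q\big(\sS(\widehat{e(u)},-\widehat{\nabla^2v},\hat s)\big)\ge cn_k^2.
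\end{equation}

\begin{lemma}\label{lem:harm}
Let $w$ be a standard Gaussian vector in a translation invariant subspace of $(\cD,\|\cdot\|)$. Then
\[ \E n_k^2\le C\theta\quad(|k|\le c_1L),\qquad \E\big|\widehat{w(\cdot+p_j)}(k)\big|^2\le C\theta\eps^4\quad(|k|>c_1L). \]
If $w\sim\gamma$, then $\E|\hat v(k)|^2=(1+O(\eps|k|))\,\theta/\Qb(k\otimes k)$ for $0<|k|\le c_1L$.
\end{lemma}

\begin{proof}
Since $\|w\|^2=\theta^{-1}\eps^{-4}\sum_kQ(\widehat{Dw}(k))$, we have $\E|\widehat{Dw}(k)|^2\le C\theta\eps^4$. The first bound follows from \eqref{eq:symbol}. Lemma~\ref{lem:rigid}b), applied to a single Fourier mode, gives $\eps^2|k|^2|\widehat{w(\cdot+p_j)}(k)|\le C|\widehat{Dw}(k)|$, and hence the second bound. These deterministic estimates also show that $\|\cdot\|$ is a norm. The last assertion follows from \eqref{eq:symbol}, because by \eqref{eq:orth}
\[ Q(\sS(G,K,s))=\Qm(G)+\Qb(K)+Q\big(\sS(0,0,s-s^*(G,K))\big). \qedhere \]
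\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}c)]
Let $w\sim\gamma$. By \eqref{eq:longwave} and Lemma~\ref{lem:harm}, all Fourier coefficients of $\eps^{-1}\bar\nabla w-B(\nabla v)Z$ have variance at most $C\theta\eps^2$. So \eqref{eq:Aeps} and \eqref{eq:cubic} give
\[ |\theta A_\eps-\E g(v)|\le C\theta\Big(1+\sum_{0<|k|\le c_1L}\frac\eps{|k|}\Big)\le C\theta. \]
Again by Lemma~\ref{lem:harm},
\[ \E g(v)=\frac\theta2\sum_{0<|k|\le c_1L}\frac{k\otimes k}{\Qb(k\otimes k)}+O(\theta)=\theta\,\mathsf M\log L+O(\theta), \]
as $\cL^*$ has covolume $4\pi^2$.
\end{proof}

\subsection{Gaussian Estimates}

We use two classical facts. First, a polynomial $P$ of degree at most $l$ in Gaussian variables, or an $L^2$ limit of such polynomials, satisfies
\begin{equation}\label{eq:hyper}
 \|P\|_q\le(q-1)^{l/2}\|P\|_2\quad(q\ge2),\qquad \Prob\big(|P|>t\|P\|_2\big)\le C_l\exp(-c_lt^{2/l}),
\end{equation}
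with constants depending only on $l$, see \cite[Chapters 5 and 6]{Jan}. In particular, $\|P\|_2\le C_l\|P\|_1$. Second, if $\gamma'$ is the standard Gaussian measure on a Euclidean space and $\mu'$ is a probability measure with finite relative entropy, then by \cite{Tal} there are random vectors $\Phi$ and $\sh$ with
\begin{equation}\label{eq:talagrand}
 \Phi\sim\gamma',\qquad\Phi+\sh\sim\mu',\qquad\tfrac12\E\|\sh\|^2\le\Ent(\mu'|\gamma').
\end{equation}

Adapting a notation from random matrix theory, we write $X\prec b$ or $X=O_\prec(b)$ if for every $\tau>0$ there is a $\tau'>0$ such that $\Prob(|X|>L^\tau b)\le L^{-\tau'}$ for large $L$. A random element $w$ of $\cD$, or its law, is called \emph{tame} if it can be coupled with $\Phi\sim\gamma$ such that $\|w-\Phi\|\prec1$. Tame configurations obey all polynomial estimates which hold for the harmonic measure.

\begin{lemma}\label{lem:tame}
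Let $(P_i)$ be a family of $L^{O(1)}$ polynomials of bounded degree on $\cD$ with $\|P_i\|_{L^2(\gamma)}\le L^{o(1)}$. Then every moment of $\max_i|P_i|$ under $\gamma$ is at most $L^{o(1)}$, and $\max_i|P_i(w)|\prec1$ for every tame $w$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:hyper} with large $q$. By Taylor's formula,
\[ |P(\Phi+\sh)|\le\sum_j\|D^jP(\Phi)\|_{\rm HS}\,\|\sh\|^j. \]
If $P$ has degree $l$, its Hermite expansion shows that $\E\|D^jP\|_{\rm HS}^2\le l^j\|P\|_2^2$. So the first claim applies to the nonnegative polynomials $\|D^jP_i\|_{\rm HS}^2$, and the second claim follows.
\end{proof}

By a \emph{field} we mean a function on $\Lambda$ which depends polynomially and translation covariantly on $w$ and is centered under $\gamma$. Its Fourier coefficients are mutually orthogonal in $L^2(\gamma)$. We call a field $\phi$ \emph{white} if $\E|\hat\phi(k)|^2\le L^{o(1)}\eps^2$ for all $k$. A linear field is \emph{logarithmic} if this bound holds for $k=0$ and $\E|\hat\phi(k)|^2\le L^{o(1)}|k|^{-2}$ for $k\ne0$. The values of a logarithmic field have variance at most $L^{o(1)}$. By \eqref{eq:longwave} and Lemma~\ref{lem:harm},
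\begin{equation}\label{eq:types}
\begin{gathered}
 \eps^{-1}Dw\text{ is white},\qquad \E|\hat v_w(k)|^2\le C\theta|k|^{-4},\\
 \eps^{-1}\bar\nabla w\ \text{ and }\ \eps^{-1}\big(w(\cdot+z)-v_we_3\big),\ z\in\cC,\ \text{ are logarithmic}.
\end{gathered}
\end{equation}
For linear fields $\phi,\psi$, Wick's theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:product}
 \E\big|\widehat{(\phi\psi)^\circ}(k)\big|^2\le2\sum_q\E|\hat\phi(q)|^2\,\E|\hat\psi(k-q)|^2.
\end{equation}

\begin{lemma}\label{lem:white}
{\rm a)} If $\phi$ is linear and white and $\psi,\chi$ are logarithmic, then $(\phi\psi)^\circ$ is white and $\|\av{\phi\psi\chi}\|_{L^2(\gamma)}\le L^{o(1)}\eps$.

\smallskip\noindent{\rm b)} If $\phi$ is white, there is a maximum $\Xi$ of polynomials as in Lemma~\ref{lem:tame} such that
\[ |\av{\phi\sigma}|\le\Xi\,\big(\av{|\partial\sigma|}+\eps|\av\sigma|\big)\quad\text{for all }\sigma\colon\Lambda\to\R. \]
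\end{lemma}

\begin{proof}
The first claim in a) follows from \eqref{eq:product}. The component of $\av{\phi\psi\chi}$ in the third Wiener chaos has variance at most $L^{o(1)}\eps^2(\sum_q(1+|q|)^{-2})^2$. The remaining component is $\E(\psi\chi)\av\phi+\E(\phi\chi)\av\psi+\E(\phi\psi)\av\chi$, and each of these averages has variance at most $L^{o(1)}\eps^2$.

For b) write $\phi=\av\phi+\partial^*\psi$ with $\psi=\partial(\partial^*\partial)^{-1}(\phi-\av\phi)$. Then
\[ \E|\psi(x)|^2\le L^{o(1)}\sum_{k\ne0}\frac{\eps^2}{\eps^2|k|^2}\le L^{o(1)}, \]
and the claim follows by summation by parts.
\end{proof}

By Lemma~\ref{lem:harm}, these statements remain true if $\gamma$ is replaced by the standard Gaussian measure on a translation invariant subspace.

\subsection{Construction of the Limit Measure}

\begin{lemma}\label{lem:quartic}
Let $v$ be a centered stationary Gaussian trigonometric polynomial with $\hat v(0)=0$ and $\E|\hat v(k)|^2\le\varsigma|k|^{-4}$. Then, for $N\ge2$ and all $k$,
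\begin{gather*}
 \E\cY(v_N)\le C\varsigma^2\log N,\qquad \big\|(\cY(v)-\cY(v_N))^\circ\big\|_2\le C\varsigma^2N^{-1}\sqrt{\log N},\\
 \big\|\big(\widehat{g(v)}(k)-\widehat{g(v_N)}(k)\big)^\circ\big\|_2\le C\varsigma N^{-1}\sqrt{\log N}.
\end{gather*}
\end{lemma}

\begin{proof}
We may assume $\varsigma=1$. The square of the last norm is bounded by a constant times $\sum_{|q|>N,\,q\ne k}|q|^{-2}|k-q|^{-2}\le CN^{-2}\log N$.

For $k\ne0$, the kernel of the multiplier $\Pi$ consists of the matrices $G$ with $Gk^\perp\cdot k^\perp=0$. Hence, with some $0\le Y(k)\le C$,
\[ \cY(v)=\sum_{k\ne0}Y(k)\Big|\sum_{p+q=k}t(p,q)\,|p|^2\hat v(p)\,|q|^2\hat v(q)\Big|^2,\qquad t(p,q)=\frac{(p\times q)^2}{|p+q|^2|p|^2|q|^2}. \]
Since $|p\times q|\le|p+q|\min(|p|,|q|)$, we have $t(p,q)\le\max(|p|,|q|)^{-2}$. We expand $\cY(v)$ in Wiener chaoses. There is no contraction within an inner sum, because $k\neq0$. Therefore
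\[ \E\cY(v_N)\le C\sum_{|p|,|q|\le N}t(p,q)^2\le C\log N. \]
Each term of $\cY(v)-\cY(v_N)$ contains a frequency larger than $N$. The sum of $t(p,q)^2$ over $p+q=k$ is at most $C|k|^{-2}$, and at most $C(N+|k|)^{-2}$ under the constraint $\max(|p|,|q|)>N$. So the fourth chaos component has variance at most
\[ C\sum_{k\ne0}|k|^{-2}(N+|k|)^{-2}\le CN^{-2}\log N. \]
In the second chaos component, the coefficient of $(|p|^4|\hat v(p)|^2)^\circ$ is bounded by
\[ C\sum_q\max(|p|,|q|,N)^{-4}\le C(N+|p|)^{-2}. \]
This component therefore has variance at most $CN^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:construct}]
Lemma~\ref{lem:quartic} and \eqref{eq:hyper} give the asserted convergence, and in fact
\begin{equation}\label{eq:Vrate}
 \|\cV-\cV_N\|_2\le\Theta^{O(1)}N^{-1/2}.
\end{equation}
Set $X_N=\theta^{-1}\cY(V_N)^\circ$. As $\cY\ge0$, we have $X_N\ge-C\theta\log N$. So for $N\le N'\le\infty$,
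\[ \Prob(X_{N'}<-1-C\theta\log N)\le\Prob(|X_{N'}-X_N|>1)\le C\exp\big(-\Theta^{-O(1)}N^{1/4}\big), \]
and the event on the left is empty for $N>N'$. Summing over dyadic $N$, we obtain $\log\E e^{-qX_{N'}}\le C_q\Theta^{O(1)}$. The first term in \eqref{eq:VN} is nonnegative and the last one is Gaussian. The inequalities of Jensen and Cauchy--Schwarz thus give
\begin{equation}\label{eq:nelson}
 \big|\log\E e^{-q\cV_N}\big|\le C_q\Theta^{O(1)}\qquad(2\le N\le\infty,\ q\ge1),
\end{equation}
where $\cV_\infty=\cV$.
\end{proof}

We now fix three frequency cutoffs,
\[ M=L^\alpha,\qquad M_0=M^{1/4},\qquad M_1=M^4. \]
Here $\alpha>0$ is so small that each of the finitely many error terms of the form $\eps M^{O(1)}$ below is at most $M^{-1}$. From now on, $\cV$ and $\cV_M$ are formed with $A^*$ in place of $A$. By Theorem~\ref{thm:main}c), $|A^*|\le L^{o(1)}$.

\begin{lemma}\label{lem:trunc}
For large $L$ we have $\|e^{-\cV}-e^{-\cV_M}\|_1\le3M^{-1/4}\cZ_{\rm vK}(A^*,f)$. The probability measure proportional to $e^{-\cV_M}\gamma_{\rm vK}$ has entropy at most $L^{o(1)}$ relative to $\gamma_{\rm vK}$. Under $\mu_{\rm vK}^{\theta,A^*}$,
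\[ \|V-V_M\|_\infty+\big\|U-(\tilde U+\cU g(V_M))_{M_0}\big\|_{H^{-2}}\prec M^{-1/4}. \]
\end{lemma}

\begin{proof}
By \eqref{eq:nelson}, the normalized densities of both measures have $L^2$ norm at most $\exp(L^{o(1)})$. This bounds the entropy. It also shows that an event of Gaussian probability at most $\exp(-L^\beta)$, $\beta>0$, has probability at most $\exp(-L^\beta/3)$ under both measures. By \eqref{eq:hyper} and \eqref{eq:Vrate} this applies to $\{|\cV-\cV_M|>M^{-1/4}\}$, and the first claim follows.

For the last claim we use the Sobolev embedding $H^{1/2,8}\subset C(\T)$. The eighth power of $\|V-V_M\|_{H^{1/2,8}}$ is a polynomial with Gaussian mean at most $L^{o(1)}M^{-4}$. The square of the $H^{-2}$ norm in the claim is a polynomial as well, and by Lemma~\ref{lem:quartic} its Gaussian mean is at most $L^{o(1)}M_0^{-2}$. We conclude with \eqref{eq:hyper} as before.
\end{proof}

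\section{Proofs}\label{sec:proofs}

\subsection{Compactness}

The next proposition takes the place of the compactness theorem in a $\Gamma$-convergence proof.

\begin{proposition}\label{prop:tame}
Let $\cD'\subset\cD$ be a translation invariant subspace with standard Gaussian measure $\gamma'$, and let $\mu'$ be the probability measure on $\cD'$ with density proportional to $e^{-E/T}$. Then there are $\Phi\sim\gamma'$ and $\sh$ with $\Phi+\sh\sim\mu'$ and $\|\sh\|\prec1$. In particular, $\mu_\eps$ is tame.
\end{proposition}

\begin{proof}
\emph{Step 1: a smooth minorant.} Convolve the indicator function of the $r_0/2$-neighborhood of $\SO(3)Z$ five times with the normalized indicator function of a ball of radius $r_0/20$, and call the result $\chi$. For small $c$, the function
\[ \tilde W(Y)=\chi(Y)W(Y)+c\,(1-\chi(Y))(1+|Y|^2) \]
is frame indifferent and coincides with $W$ in the $r_0/4$-neighborhood of $\SO(3)Z$. It satisfies $c\dist^2(\cdot,\SO(3)Z)\le\tilde W\le W$, and its derivatives of order two to four are bounded by $C$.

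\emph{Step 2: rigidity of the shift.} For arbitrary $\sh\in\cD'$ set
\begin{gather*}
 \sF=\eps^2\sS(A,0,0)+\bar\nabla\sh,\qquad d=\dist(Z+\sF,\SO(3)Z)=|Z+\sF-RZ|,\\
 \varrho=\min(|\sF|,1),\qquad J=1+|A|+\eps^{-2}\av{d^2}^{1/2},
\end{gather*}
where $R=R(x)\in\SO(3)$. Choose $z$ with $z,z+a_i\in\cC$. Then
\[ (R(x)-\Id)a_i=\sh(x+z+a_i)-\sh(x+z)+\eps^2(Aa_i,0)+O(d(x)). \]
We have $|(R-\Id)a_i|^2=-2a_i\cdot(R-\Id)a_i$, and the differences of $\sh$ average to zero by periodicity. Hence $\av{|R-\Id|^2}\le C\eps^2J$. Pointwise, $\varrho|\sF|+|\sF^\perp|\le C(d+|R-\Id|^2)$, since $\sym(R-\Id)$ is quadratic in $R-\Id$. Moreover, $\av\sF=\sS(\eps^2A,0,s)$ for some $s$, so that $|\av\sF|\le C|\av{\sF^\perp}|$ by Lemma~\ref{lem:rigid}c). Together with Lemma~\ref{lem:rigid}a) we obtain
\begin{equation}\label{eq:shift}
 \av{\varrho^2}+\av{\varrho|\sF|}+\av{|\sF^\perp|}+|\av\sF|+\av{|\partial\sF|^2}^{1/2}\le C\eps^2J.
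\end{equation}
Ladyzhenskaya's inequality $\av{\sigma^4}\le C\av{\sigma^2}(\av{\sigma^2}+L^2\av{|\partial\sigma|^2})$, applied to $\sigma=|R-\Id|$, gives $\av{|R-\Id|^4}\le C\eps^4J^3$. Consequently,
\begin{equation}\label{eq:hnorm}
 \theta\|\sh\|^2\le C\eps^{-4}\av{|\sF^\perp|^2}+C|A|^2\le CJ^3.
\end{equation}

\emph{Step 3: expansion around the shift.} Let $\Phi\sim\gamma'$ and $\sG=\bar\nabla\Phi$. We denote by $\Xi$ various functions of $\Phi$ alone, all of whose moments are at most $L^{o(1)}$. By \eqref{eq:types}, $\|\sG\|_\infty\le\Xi\eps$. We claim that, for all $\sh$,
\begin{equation}\label{eq:key}
 \eps^{-4}\big|\av{\tilde W(Z+\sF+\sG)-\tilde W(Z+\sF)-Q(\sF,\sG)-\tfrac12Q(\sG)}\big|\le\Xi J^{3/2}.
\end{equation}
We expand in $\sG$. The remainder of order four contributes at most $\Xi$.

In the term of order three we replace $D^3\tilde W(Z+\sF)$ by $Q_3$, at the cost of $\Xi\eps^{-1}\av\varrho\le\Xi J^{1/2}$. By \eqref{eq:ward}, $Q_3[\Omega Z,\Omega Z,\Omega Z]=0$. So every term of $Q_3[\sG,\sG,\sG]$ contains a factor $\sG^\perp$, and Lemma~\ref{lem:white}a) gives $|\av{Q_3[\sG,\sG,\sG]}|\le\Xi\eps^4$.

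In the term of order two we use $D^2\tilde W(Z+\sF)-Q=Q_3[\sF,\cdot,\cdot]+O(\varrho|\sF|)$ and write $\sF=\Omega Z+\sF^\perp$. By \eqref{eq:shift}, the error and the part with $\sF^\perp$ contribute at most $\Xi J$. What is left is
\[ Q_3[\Omega Z,\sG,\sG]=-2Q(\sG^\perp,\Omega\sG). \]
By Lemma~\ref{lem:white}a), this is $\eps^2$ times the pairing of $\Omega$ with the sum of a white field and a constant of size at most $L^{o(1)}$. By Lemma~\ref{lem:white}b) it contributes at most $\Xi\eps^{-2}(\av{|\partial\sF|}+|\av\sF|)\le\Xi J$.

The term of order one is $\sN[\sG]$, where $\sN=D\tilde W(Z+\sF)-Q(\sF,\cdot)$. We have
\[ |\sN|\le C\varrho|\sF|,\qquad|\partial_i\sN(x)|\le C\big(\varrho(x)+\varrho(x+a_i)\big)|\partial_i\sF(x)|. \]
Hence Lemma~\ref{lem:white}b) and \eqref{eq:shift} give
\[ \eps^{-4}|\av{\sN[\sG^\perp]}|\le\Xi\eps^{-3}\big(\av{\varrho^2}^{1/2}\av{|\partial\sF|^2}^{1/2}+\eps\av{\varrho|\sF|}\big)\le\Xi J^{3/2}. \]
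For the remaining part $\Omega Z$ of $\sG$, frame indifference yields
\[ \sN[\Omega Z]=D\tilde W(Z+\sF)[\Omega Z]=-D\tilde W(Z+\sF)[\Omega\sF]. \]
As $|D\tilde W(Z+\sF)|\le Cd$, this is bounded by $Cd\varrho|\Omega|$ and contributes at most $\Xi\eps^{-3}\av{d\varrho}\le\Xi J^{3/2}$. This proves \eqref{eq:key}.

\emph{Step 4: the entropy balance.} Let $\mathcal P(w)=E(w)/T-\frac12\|w\|^2$, so that $\mu'=e^{-\mathcal P}\gamma'/\cZ'$ with $\cZ'=\int e^{-\mathcal P}d\gamma'$. Since $\eps^{-1}\sG^\perp$ is white, $|\av{Q(\sF-\bar\nabla\sh,\sG)}|\le\Xi\eps^4$. For the load, Poincaré's inequality in $\ell^1$, Lemma~\ref{lem:rigid}b) and $|\sF|\le\varrho+\varrho|\sF|$ give $|\av{fv_{\Phi+\sh}}|\le\Xi J$. Now \eqref{eq:key} and Young's inequality imply
\begin{equation}\label{eq:coercive}
 \theta\big(\mathcal P(\Phi+\sh)+\tfrac12\|\sh\|^2\big)\ge\eps^{-4}\av{\tilde W(Z+\sF)}-\Xi J^{3/2}\ge cJ^2-\Xi.
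\end{equation}
For $\sh=0$ we have $J\le C(1+|A|)$. On the event $\{\Xi\le2\E\Xi\}$, which has probability at least $\frac12$, all discrete gradients are then close to $Z$. There $W=\tilde W$ and $E_{\rm nonpen}=0$, and \eqref{eq:key} gives $\mathcal P(\Phi)\le L^{o(1)}$. Hence $-\log\cZ'\le L^{o(1)}$.

As $E$ grows at least quadratically, $\mathcal P$ is $\mu'$-integrable, and $\Ent(\mu'|\gamma')=-\int\mathcal P\,d\mu'-\log\cZ'$. For the coupling \eqref{eq:talagrand} this means
\[ \E\big(\mathcal P(\Phi+\sh)+\tfrac12\|\sh\|^2\big)\le-\log\cZ'\le L^{o(1)}. \]
By \eqref{eq:coercive}, $\E J^2\le L^{o(1)}$. Markov's inequality and \eqref{eq:hnorm} give $\|\sh\|\prec1$.
\end{proof}

\subsection{Corotating Coordinates}

For $w\in\cD$ with long wave coordinates $(u,v,s)$ we set
\[ \tilde U=u_{M_0},\qquad V=v_M,\qquad \xi=w-\cI\big(\tilde U,V,s^*(e(\tilde U),-\nabla^2V)\big). \]
Then $(\tilde U,V,\xi)$ are linear coordinates on $\cD$. The vibration $\xi$ ranges over the translation invariant subspace $\cD^0=\{w:\tilde U=0,\ V=0\}$. We also set
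\[ \eta=w-\cI(0,V,0),\qquad v_w-V=v_\xi=v_\bullet+v_\infty, \]
where $v_\bullet$ contains the frequencies $M<|k|\le M_1$. Under $\gamma$, both $\xi$ and $\eta$ satisfy \eqref{eq:types}. By Lemmas~\ref{lem:harm} and \ref{lem:tame}, every tame $w$ satisfies
\begin{equation}\label{eq:sizes}
\begin{gathered}
 \max_kn_k\prec1,\qquad\|\nabla V\|_\infty\prec1,\qquad\|\nabla^2V\|_\infty\prec M,\qquad\|v_\infty\|_\infty\prec M_1^{-1},\\
 \|v_\bullet\|_\infty+\|\eta_3\|_\infty\prec M^{-1},\qquad\|w'\|_\infty+\|\eta'\|_\infty+\|\bar\nabla w\|_\infty+\|\bar\nabla\eta\|_\infty\prec\eps.
\end{gathered}
\end{equation}

With $b(p)=\eps\nabla V(\eps p')$ and $G=A+g(V)-v_\bullet\nabla^2V$ we define
\begin{align*}
 \varphi_0(w)&=\cI\big(\cU G,\,0,\,s^*(\Pi G,0)-s^{\nabla V}\big),\\
 \varphi_1(w)&=\big(-\tfrac12\eta_3\,b,\ 0\big),\qquad \varphi_2(w)=\big(0,\ b\cdot\eta'-\lambda(\eps p')\big).
\end{align*}
Here $\lambda$ is the part of $x\mapsto(b\cdot\eta')(x+p_1)$ with frequencies $|k|\le M$. These maps take values in $\cD$; for $\varphi_1$ this is due to $\av{v_\xi\nabla V}=0$. Set
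\[ \Psi_i=\id+\varphi_i,\qquad\Psi=\Psi_1\circ\Psi_2\circ\Psi_1\circ\Psi_0. \]
The map $\Psi_0$ relaxes the membrane stress. The other three maps rotate $\eta$, through the familiar factorization of a rotation into three shears.

\begin{lemma}\label{lem:Psi}
$\Psi$ is a volume preserving bijection of $\cD$ which leaves $V$ unchanged. If $w$ is tame, so are $\Psi_i^{\pm1}(w)$ and $\Psi^{\pm1}(w)$.
\end{lemma}

\begin{proof}
The map $\varphi_0$ depends only on $v_w$, the map $\varphi_1$ only on $w_3$, and the map $\varphi_2$ only on $V$ and $w'$. In each case $\Psi_i$ does not change these variables. So $\Psi_i^{-1}=\id-\varphi_i$, and $\Psi_i$ preserves volume by Fubini's theorem.

It remains to show $\|\varphi_i(w)\|\prec1$ for tame $w$. By \eqref{eq:sizes} we have $\|G\|_\infty\prec1$, and \eqref{eq:symbol} gives the claim for $\varphi_0$. Furthermore,
\[ |\bar\nabla\varphi_1|\le C\eps\|\nabla V\|_\infty\|\bar\nabla\eta\|_\infty+C\eps^2\|\nabla^2V\|_\infty\|\eta_3\|_\infty\prec\eps^2. \]
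Finally, $\|\lambda\|_{L^2}\le\|b\cdot\eta'\|_\infty\prec\eps^2$, so that $\av{|\bar\nabla\varphi_2|^2}\prec\eps^4$.
\end{proof}

\subsection{Expansion of the Energy}

In the new coordinates the energy separates. Let
\[ \mathcal H(w)=\frac1T\sum_{x\in\Lambda}W(Z+\bar\nabla\xi(x))+\frac1{2\theta}\int_\T\Qm(e(\tilde U))+\Qb(\nabla^2V)\;+\;\cV_M(V). \]

\begin{proposition}\label{prop:expand}
There is a number $c_\eps$, independent of $A$ and $f$, such that for every tame $w$
\[ E(\Psi(w))/T=\mathcal H(w)+c_\eps+O_\prec(M^{-1/2}). \]
\end{proposition}

\begin{proof}
Expectations and centering refer to $\gamma$, and variance bounds are transferred to $w$ by Lemma~\ref{lem:tame}. We call a random function $\sigma$ on $\Lambda$ \emph{slow} if $\|\sigma\|_\infty+L\|\partial\sigma\|_\infty\prec M^{O(1)}$. Products of slow functions are slow, and $v_\xi$ is slow. By Lemma~\ref{lem:white}b),
\begin{equation}\label{eq:slow}
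 \av{\phi\sigma}\prec\eps M^{O(1)}\le M^{-1}\qquad\text{for $\phi$ white and $\sigma$ slow}.
\end{equation}

\emph{Step 1: the strain.} Multiplying the three shears gives
\[ \Psi(w)=\cI(0,V,0)+R^\flat\big(\xi+\cI(U,0,s^*(\bar G,-\nabla^2V)-s^{\nabla V})\big)-\lambda\,(-\tfrac12b,1), \]
where $U=\tilde U+\cU G$, $\bar G=e(\tilde U)+\Pi G=e(U)+G$, and
\[ R^\flat=\begin{pmatrix}\Id-\frac12b\otimes b&-b+\frac14|b|^2b\\ b^T&1-\frac12|b|^2\end{pmatrix}=\Id+B(b)+\tfrac12B(b)^2+O(|b|^3). \]
Here $\lambda$ is evaluated at the tame configuration $\Psi_1\Psi_0(w)$. By \eqref{eq:sizes}, the functions $V$, $U$, $\bar G$ and $\eps^{-2}\lambda$ are trigonometric polynomials of degree at most $2M_1$ whose coefficients are $O_\prec(M^{O(1)})$. Their derivatives are therefore slow, and so are the normalized Taylor remainders which follow.

Let $R_x=\exp B(b(x))$. Up to $\eps^3$ times a slow function, we have
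\begin{align*}
 R_x^T\big(Z+\bar\nabla\cI(0,V,0)\big)&=Z-\tfrac12B(b)^2Z+\eps^2\sS(0,-\nabla^2V,0)\\
 &=Z+\eps^2\sS(g(V),-\nabla^2V,s^{\nabla V}),\\
 R_x^TR^\flat(x+z)&=\Id+\eps^2B(\nabla^2V\,z'),\qquad z\in\cC.
\end{align*}
With the same accuracy, the term $R^\flat\cI(U,0,s)$ contributes $\eps^2\sS(e(U),0,s)+\eps^2\Omega_UZ$ to the rotated discrete gradient, the imposed strain contributes $\eps^2\sS(A,0,0)$, and the term with $\lambda$ contributes nothing. For the remaining term $R^\flat\xi$ we write $\xi(x+z)=v_\xi(x)e_3+\eps\zeta_z(x)$, with logarithmic fields $\zeta_z$, and use $B(a)e_3=(-a,0)$.

Altogether, the deformation $y$ which belongs to $\Psi(w)$ satisfies
\begin{equation}\label{eq:strain}
 R_x^T\bar\nabla y=Z+\eps F+\eps^2(\Delta+\Delta')+\eps^3\big(\sigma+\ell(\nabla^2V,\zeta)\big)+O_\prec(\eps^4M^{O(1)}),
\end{equation}
where $\sigma$ is slow, $\ell$ is a deterministic bilinear map of norm at most $C$, and
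\[ F=\eps^{-1}\bar\nabla\xi,\qquad\Delta=\sS^*(\bar G,-\nabla^2V)+\Omega_UZ,\qquad\Delta'=-v_\infty\,\sS(\nabla^2V,0,0). \]
Let $\|\cdot\|_{\mathcal A}$ denote the sum of the moduli of the Fourier coefficients. This norm is submultiplicative. From \eqref{eq:sizes} we get $\|\nabla V\|_{\mathcal A}\prec M$ and $\|v_\bullet\|_{\mathcal A}\prec1$, and further
\begin{equation}\label{eq:wiener}
 \|e(\tilde U)\|_{\mathcal A}\prec M_0^2,\qquad\|\nabla^2V\|_{\mathcal A}+\|\Delta\|_{\mathcal A}\prec M^2,\qquad\|\Delta'\|_\infty\prec M^{-3}.
\end{equation}

\emph{Step 2: Taylor expansion.} We have $\|F\|_\infty\prec1$. By frame indifference and \eqref{eq:strain},
\begin{equation}\label{eq:taylor}
\begin{split}
 \eps^{-4}\av{W(\bar\nabla y)-W(Z+\eps F)}
 &=\eps^{-1}\av{Q(F,\Delta+\Delta')}+\av{Q(F,\sigma+\ell(\nabla^2V,\zeta))}\\
 &\quad+\tfrac12\av{Q_3[F,F,\Delta]}+\tfrac12\av{Q(\Delta)}+O_\prec(M^{-1}).
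\end{split}
\end{equation}
In the second line we have dropped $\Delta'$ by means of \eqref{eq:wiener}.

We show that the two terms in the first line of the right hand side are $O_\prec(M^{-1})$. They depend on $F$ only through the white field $F^\perp$. The term with $\sigma$ is covered by \eqref{eq:slow}. So is the term with $\ell$, because $(F^\perp\otimes\zeta)^\circ$ is white and $\av{\nabla^2V}=0$. By \eqref{eq:product}, the Fourier coefficients of $\eps^{-1}v_\infty F^\perp$ at $k\ne0$ are $O_\prec(M_1^{-1})$, so the term with $\Delta'$ is $O_\prec(M^2/M_1)$. Finally, let $(u',v',s')$ be the long wave coordinates of $\xi$, truncated at $2M_1$. By \eqref{eq:longwave} and \eqref{eq:orth},
\[ \eps^{-1}\av{Q(F,\Delta)}=\int_\T\Qm\big(e(u'),e(\tilde U)+\Pi G\big)+\Qb(\nabla^2v',\nabla^2V)\;+\;O_\prec(\eps M^{O(1)}). \]
The integral vanishes. Indeed, $\Pi G$ is orthogonal to $e(u')$, and neither $u'$ and $\tilde U$ nor $v'$ and $V$ have a frequency in common.

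\emph{Step 3: the cubic term.} Write $F=B(\nabla v_\bullet)Z+F'$. By \eqref{eq:longwave} and \eqref{eq:types},
\[ \E|\widehat{F'}(k)|^2\le L^{o(1)}(M_1+|k|)^{-2}. \]
By \eqref{eq:product}, the centered product of $F'$ with a logarithmic field has Fourier coefficients $O_\prec(M_1^{-1})$, and its pairing with $\Delta$ is $O_\prec(M^{-2})$. Moreover, $\av\Delta=\sS^*(G_0,0)$ with $G_0=A+\int g(V)\prec1$. Therefore \eqref{eq:cubic} gives
\[ \tfrac12\av{Q_3[F,F,\Delta]}=\int_\T\Qm\big(g(v_\bullet)^\circ,\bar G\big)+\tfrac12\big(\E Q_3[F,F,\cdot]\big)[\sS^*(G_0,0)]+O_\prec(M^{-2}). \]
The fields $F$ and $\eps^{-1}\bar\nabla w$ agree at frequencies $|k|>M$. At frequencies $|k|\le M$ they equal $0$ and $B(\nabla V)Z$, respectively, up to white fields. Hence \eqref{eq:Aeps}, \eqref{eq:cubic} and Lemma~\ref{lem:harm} show that the second term on the right equals
\[ \Qm(\Gamma,G_0)+O_\prec(\eps M),\qquad\Gamma=\theta A_\eps-\int g(V_M)\,d\gamma_{\rm vK}. \]

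\emph{Step 4: the continuum energy.} By {\bf (S)} and orthogonality,
\[ \av{Q(\Delta)}=\int_\T\Qm(e(\tilde U))+\Qb(\nabla^2V)+\Qm(\Pi G). \]
By Lemma~\ref{lem:quartic}, the Fourier coefficients of $g(v_\bullet)^\circ$ are $O_\prec(M^{-1})$. Its pairing with $e(\tilde U)+G_0$ is thus $O_\prec(M_0^2/M)=O_\prec(M^{-1/2})$. Next,
\[ g(V+v_\bullet)=G-A+g(v_\bullet)+e(v_\bullet\nabla V), \]
and $\Pi$ annihilates the last term. Consequently,
\[ \int_\T\tfrac12\Qm(\Pi G-G_0)+\Qm\big(g(v_\bullet)^\circ,\Pi G-G_0\big)=\cY(V+v_\bullet)-\cY(v_\bullet). \]
We apply Lemma~\ref{lem:quartic} with $N=M$ to $V+v_\bullet$ and to $v_\bullet$. It shows that the right hand side equals $\cY(V)$ up to a constant and an error $O_\prec(M^{-1})$. The remaining terms with $G_0$ are
\[ \tfrac12\Qm(G_0)+\Qm(\Gamma,G_0)=\tfrac12\Qm(G_0+\Gamma)-\tfrac12\Qm(\Gamma). \]
Here $G_0+\Gamma$ is precisely the argument of $\Qm$ in \eqref{eq:VN}, for $N=M$ and with $A^*$ in place of $A$. Neither of the two constants depends on $A$ or $f$.

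As $\Psi(w)$ is tame and has the same $V$ as $w$, \eqref{eq:sizes} gives $\av{fv_{\Psi(w)}}=\int fV+O_\prec(M^{-1})$. It also shows that $E_{\rm nonpen}(y)=0$ outside an event of polynomially small probability. Since $E/T=\theta^{-1}(\eps^{-4}\av{W(\bar\nabla y)}+\av{fv_{\Psi(w)}})$ there, the proof is complete.
\end{proof}

\subsection{Convergence of the Gibbs Measures}

\begin{proof}[Proof of Theorem~\ref{thm:main}a) and b)]
Let $\pi$ be the probability measure on $\cD$ with density proportional to $e^{-\mathcal H}$. Under $\pi$ the coordinates $\tilde U$, $V$ and $\xi$ are independent. We first show that $\pi$ is tame. Consider the norm
\[ \|w\|_*^2=\frac1\theta\int_\T\Qm(e(\tilde U))+\Qb(\nabla^2V)\;+\;\|\xi\|^2 \]
and its standard Gaussian measure $\gamma_*$. We apply Proposition~\ref{prop:tame} to $\xi$, with $\cD'=\cD^0$, $A=0$, $f=0$ and $E_{\rm nonpen}=0$. To $V$ we apply Lemma~\ref{lem:trunc} and \eqref{eq:talagrand}. This yields a coupling of $\pi$ and $\gamma_*$ at $\|\cdot\|_*$-distance $O_\prec(1)$.

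The forms $\|\cdot\|^2$ and $\|\cdot\|_*^2$ both split over frequencies, and they agree for $|k|>M$. The remaining frequencies span a space of dimension at most $CM^2$, on which their ratio is $1+O(\eps M)$ by \eqref{eq:symbol} and \eqref{eq:orth}. So the total variation distance between $\gamma$ and $\gamma_*$ is at most $C\eps M^3$. It follows that $\pi$ is tame.

Let $\tilde\mu$ be the image of $\mu_\eps$ under $\Psi^{-1}$. By Proposition~\ref{prop:tame} and Lemma~\ref{lem:Psi} it is tame and has the density $e^{-E\circ\Psi/T}/\cZ_\eps(A,f)$. Proposition~\ref{prop:expand} now shows that the set
\[ \big\{w\in\cD:\ |E(\Psi(w))/T-\mathcal H(w)-c_\eps|\le M^{-1/4}\big\} \]
has probability at least $1-L^{-\beta}$ under both $\pi$ and $\tilde\mu$, for some $\beta>0$. Comparing the two densities on this set and decreasing $\beta$, we find
\begin{equation}\label{eq:TV}
 \|\tilde\mu-\pi\|_{\rm TV}+\Big|\log\cZ_\eps(A,f)+c_\eps-\log\int_\cD e^{-\mathcal H}dw\Big|\le L^{-\beta}.
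\end{equation}
The last integral is the product of $\int e^{-\cV_M}d\gamma_{\rm vK}$ and a factor which does not depend on $A$ or $f$. With Lemma~\ref{lem:trunc} this proves b).

To prove a), denote the fields in the definition of $\mu_{\rm vK}^{\theta,A^*}$ by $\tilde U^\infty,U^\infty,V^\infty$. By \eqref{eq:TV} and Lemma~\ref{lem:trunc} they can be coupled with $w\sim\tilde\mu$ such that
\[ (\tilde U,V)=(\tilde U^\infty_{M_0},V^\infty_M) \]
outside an event of polynomially small probability. The configuration $\Psi(w)$ has the law $\mu_\eps$. By \eqref{eq:sizes}, its third component differs from $V(\eps p')$ by $O_\prec(M^{-1})$, uniformly in $p$. Lemma~\ref{lem:trunc} then gives the estimate for the deflection.

Let $u_\eps$ be formed with $\Psi(w)$. Its Fourier coefficients are bounded by $\eps^{-1}\|\Psi(w)'\|_\infty\prec1$. So the frequencies $|k|>M_0$ contribute $O_\prec(M_0^{-1})$ to its $H^{-2}$ norm. For $|k|\le M_0$ the normalization $\sum_j(p_j)_3=0$ shows that $\hat u_\eps(k)$ is the coefficient of the long wave coordinate $u$ of $\Psi(w)$, up to $O_\prec(\eps)$. Since $\|\varphi_1\|_\infty\prec\eps M^{-1}$ on tame configurations, we get
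\[ \hat u_\eps(k)=\widehat{\tilde U}(k)+\widehat{\cU G}(k)+O_\prec(M^{-1}). \]
By \eqref{eq:product}, the Fourier coefficients of $v_\bullet\nabla^2V$ are $O_\prec(M^{-1})$, so $\cU G$ can be replaced by $\cU g(V)$ here. Lemma~\ref{lem:trunc} now yields $\|u_\eps-U^\infty\|_{H^{-2}}\prec M^{-1/4}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regimes}]
a) The convergence is immediate from Theorem~\ref{thm:main}. Fix $k\ne0$ and condition on all Fourier coefficients of $V$ except $\hat V(\pm k)$. Then $\cV$ is a polynomial in the real and imaginary parts of $\hat V(k)$. As $\cY$ vanishes on plane waves, its leading term is $\frac1{2\theta}\Qm(k\otimes k)|\hat V(k)|^4$. So the conditional law is not Gaussian.

b) Comparing $A$ with $-\theta A_\eps$ in Theorem~\ref{thm:main}b) shows that $\cZ_{\rm vK}(A^*,f)$ is bounded away from zero. The first term in \eqref{eq:VN} is nonnegative, and the exponential of minus the other two is integrable. Hence $\cZ_{\rm vK}(A^*,f)\to0$ as $|A^*|\to\infty$, by dominated convergence. So $A^*$ is bounded, and Theorem~\ref{thm:main}c) gives the claim.

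c) By Theorem~\ref{thm:main} it suffices to consider $V$ under $\mu_{\rm vK}^{\theta,A^*}$, where $\theta\to0$ and $A^*\to A+t\mathsf M$. Under $\gamma_{\rm vK}$, the field $V$ satisfies the Gaussian large deviation principle in $C(\T)$ with speed $1/\theta$ and rate function $\frac12\int\Qb(\nabla^2V)$. The entries of the triple $(V,\int g(V)^\circ,\lim_N\cY(V_N)^\circ)$ scale like $\theta^{1/2}$, $\theta$ and $\theta^2$. So by Lemma~\ref{lem:quartic} and \eqref{eq:hyper}, for fixed $\tau>0$ and $N$ and small $\theta$, the triple is within distance $\tau$ of $(V,\int g(V_N),\cY(V_N))$, except on an event of probability $C\exp(-c_\tau N^{1/4}/\theta)$.

The latter triple is a continuous function of $V$. As $N\to\infty$ it converges to $(V,\int g(V),\cY(V))$, uniformly on bounded subsets of $H^2$, because $H^2$ embeds compactly into $W^{1,4}$. These are the hypotheses of the extended contraction principle \cite[Theorem 4.2.23]{DZ}, which transfers the large deviation principle to the first triple.

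Now $\theta\cV$ is a continuous function of this triple and of $A^*$. By the same scaling and the proof of Proposition~\ref{prop:construct}, $\E e^{-2\cV}\le e^{C/\theta}$, where $C$ may depend on $f$. Varadhan's lemma \cite[Section 4.3]{DZ} therefore shows that under $\mu_{\rm vK}^{\theta,A^*}$ the field $V$ satisfies a large deviation principle with the good rate function
\[ \min_UE_{\rm vK}(U,V;A+t\mathsf M)-\min_{U,V}E_{\rm vK}(U,V;A+t\mathsf M). \]
In particular, it concentrates on the zero set of this function.
\end{proof}

\end{document}
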